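\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\h}{\hbox}
\newcommand{\nin}{\par\noindent}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\QQ}{\overline{\mathbf Q}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\NL}{{\rm NL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\begin{document}
\title[Non-abelian Hodge loci and stable limits]{Fields of definition of non-abelian Hodge loci and stable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
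\begin{abstract}
Consider a family of pointed curves over a countable algebraically closed field $k\subset\C$. We prove that the image in the base of an algebraic component of its non-abelian Hodge locus is defined over $k$ as soon as one stable limit along the component is defined over $k$. If the local systems on one stable limit are of geometric origin, then every $\Aut(\C)$-conjugate of every point of the component is again an integral variation of Hodge structure. The general problem of fields of definition is reduced to isolated points for the punctured sphere, where it remains open. These results follow from a non-abelian theorem of the fixed part at a singular fiber, which we prove by an energy estimate.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bs\nin
Fix a countable algebraically closed field $k\subset\C$. Let $L$ be a semisimple complex local system on a hyperbolic curve. We call $L$ {\it Hodge} if it underlies a polarizable complex variation of Hodge structure, and {\it integral} if its traces are algebraic integers. We call it an {\it integral variation} if it is integral and ${}^{\tau}\!L:=L\otimes_{\C,\tau}\C$ is Hodge for all $\tau\in\Aut(\C)$. The complex direct factors of polarizable variations of $\Z$-Hodge structure have this property \cite{De4}.
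\sk
Let $X\to S$ be a family of hyperbolic curves defined over $k$. The isomorphism classes of integral semisimple local systems of rank $r$ on the fibers form a covering space $p:\M\to S$. The integral variations form the non-abelian Hodge locus $\NL\subset\M$, see \cite[\S12]{Si3}. A {\it special subvariety} is an irreducible closed analytic subset $Y\subset\M$ which lies in $\NL$, is finite over a closed algebraic subvariety $Z=p(Y)$ of $S$, and is maximal with these properties. Simpson conjectured that the irreducible components of $\NL$ are algebraic, hence special \cite[Conj.~12.3]{Si3}. Engel and Tayou \cite{ET} proved this for $\Q$-anisotropic monodromy. We do not assume it.
\sk
Simpson also conjectured that integral variations are of geometric origin \cite[Conj.~12.4]{Si3}. This has two arithmetic consequences. For $\sigma\in\Aut(\C)$, let $L^{\sigma}$ be the local system on the conjugate curve obtained by conjugating the regular singular flat bundle of $L$, see \cite{De1}. Call $L$ {\it absolute} if every $L^{\sigma}$ is an integral variation.
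\sk\nin
(A) The image $Z$ of a special subvariety should be defined over $k$.
\sk\nin
(B) Every point of a special subvariety should be absolute.
\sk\nin
We show that both statements can be checked on a single fiber, which may be singular.
\sk
By a {\it degeneration} we mean a family of stable pointed curves over a smooth connected affine curve $\Bb$ which is smooth over $B:=\Bb\setminus\{b_0\}$. The fiber over $b_0$ is allowed to be smooth. Removing its nodes and marked points leaves hyperbolic curves $U_1,\dots,U_m$. An {\it invariant local system} is a semisimple local system $L$ on a punctured fiber $X_b$ $(b\in B)$ which is quasi-unipotent at the marked points, and whose isomorphism class is fixed by $\pi_1(B,b)$. It determines a local system $L_b$ on each $X_b$. Topologically $U_i$ is a subsurface of $X_b$ for $b$ near $b_0$, and we write $\psi_iL$ for the semisimplification of the restriction of $L_b$ to $U_i$. If these data come from a morphism of $B$ to the normalization of $Y$, then $(U_i,\psi_iL)_i$ is called a {\it limit} of $Y$.
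\ms\nin
{\bf Theorem~1.} {\it Let $Y$ be a special subvariety. Suppose it has a limit such that, for each $i$, either $U_i$ is defined over $k$ or $\psi_iL$ is of geometric origin. Then $Z=p(Y)$ is defined over $k$.}
\ms\nin
{\bf Theorem~2.} {\it Suppose $Y$ has a limit in which every $\psi_iL$ is of geometric origin, or more generally absolute. Then $L$ is absolute for every $(s,L)\in Y$. If in addition $s\in S(k)$, then the flat bundle of $L$ is defined over $k$.}
\ms
For ordinary Hodge loci, Saito and Schnell \cite{SS} proved that a component with a $k$-point is defined over $k$. We use their method of spreading out a subvariety while one of its points stays fixed. Other criteria in that setting are due to Voisin \cite{Vo} and to Klingler, Otwinowska and Urbanik \cite{KOU}. Theorem~2 is a non-abelian form of Deligne's Principle~B \cite{De3}. For a {\it smooth} limit, both theorems follow quickly from these ideas and the non-abelian theorem of the fixed part of Jost--Zuo, Katzarkov--Pantev and Esnault--Kerz \cite{JZ}, \cite{KP}, \cite{EK}.
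\sk
That theorem does not apply to a singular limit. The monodromy around the vanishing cycles may be infinite, and the $\psi_iL$ forget both the extension classes and the gluing at the nodes. The main new result says that this loss is only finite.
\ms\nin
{\bf Theorem~3.} {\it Let $L$ be an invariant local system on a degeneration.
\sk\nin
{\rm (i)} Up to isomorphism, only finitely many invariant local systems $L'$ satisfy $\psi_iL'\cong\psi_iL$ for all $i$.
\sk\nin
{\rm (ii)} For any $b\in B$, the local system $L_b$ is Hodge if and only if all the $\psi_iL$ are Hodge.
\sk\nin
{\rm (iii)} $L$ is integral if and only if all the $\psi_iL$ are integral.}
\ms
The closest results to (i) that we know are those of Lasell--Ramachandran \cite{LR} and Deng--Liu \cite{DL}. They concern local systems which are defined on the singular variety itself. Nearby cycles of pluriharmonic metrics and norms are studied in much greater generality in \cite{Mo2} and \cite{BBT}. The constancy of the energy along isomonodromic leaves is also used in \cite{LL}. Theorem~1 gives in particular a criterion which involves only the position of $Z$.
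\ms\nin
{\bf Corollary~1.} {\it If the closure of the image of $Z$ in the Deligne--Mumford space $\overline{M}_{g,n}$ contains a $k$-point, then $Z$ is defined over $k$. This applies whenever the closure contains a totally degenerate curve.}
\ms
We do not prove (A) or (B) in general. The next corollary, an analogue of the reduction to special points in \cite{KOU}, identifies what is left of (A). We say that $L$ {\it descends to $k$} if its curve is a fiber of a family defined over $k$, with smooth connected base $T$, such that the class of $L$ has a finite orbit under $\pi_1(T)$.
\ms\nin
{\bf Corollary~2.} {\it The following statements are equivalent.
\sk\nin
{\rm (a)} Assertion {\rm (A)} holds for all families of hyperbolic curves over $k=\QQ$.
\sk\nin
{\rm (b)} Every integral variation on a hyperbolic curve descends to $\QQ$.
\sk\nin
{\rm (c)} For every $n\ges4$, every zero-dimensional special subvariety for the universal family over $M_{0,n}$ lies over a $\QQ$-point.}
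\ms
Section~1 collects what we need about harmonic maps of finite energy. Section~2 contains the proof of Theorem~3. The arithmetic statements are deduced in Section~3.
\sk\nin
{\bf Conventions.} Varieties are reduced and quasi-projective over $\C$, and fundamental groups are topological. A hyperbolic curve is the complement of $n$ marked points in a smooth connected projective curve of genus $g$, with $2g-2+n>0$. In a family the marked points are disjoint sections. A point of an irreducible variety defined over $k$ is {\it $k$-generic} if it lies in no proper closed subvariety defined over $k$. A local system is {\it of geometric origin} if, on a dense Zariski-open subset, it is a direct factor of $R^jq_*\C$ for a smooth projective morphism $q$. Semisimple local systems are identified with points of the affine character variety.
\bs\bs
\vbox{\centerline{\bf 1. Preliminaries}
\bs\nin
This section deals with harmonic maps on a punctured curve, and with their energy in a family. Most of the material is standard.}
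\ms\nin
{\bf 1.1.~Energy.}
Let $U$ be a hyperbolic curve, and let $\pi_1(U)$ act by isometries on a complete CAT(0) space $N$. For us $N$ will be $\GL_r(\C)/{\rm U}(r)$, a Bruhat--Tits building, or $\R$. A locally Lipschitz equivariant map $u$ from the universal cover of $U$ to $N$ has an energy $E(u)=\int_U|du|^2$, which depends only on the conformal structure. The map is harmonic if it is locally minimizing. By convexity it then minimizes among the equivariant maps which agree with it outside a compact subset of $U$, see \cite{GS}, \cite{KS}.
\sk
Let $\delta\ges0$ be a locally Lipschitz function on $U$ with $d\delta\in L^2$. There are compactly supported Lipschitz functions $s_j:U\to[0,1]$, increasing to $1$, such that
$$(1+\delta)\,ds_j\to0\quad\h{in}\,\,L^2.
\leqno(1.1.1)$$
To construct them, take a smooth $\phi_0\ges0$ equal to $\log(-\log|z|)$ in a coordinate $z$ near each puncture. Then $\phi:=1+\delta+\phi_0$ is proper and $d\phi\in L^2$. Put $s_j=\min(1,\max(0,2-\phi/j))$. The form in (1.1.1) is supported on $\{\phi\ges j\}$ and is bounded by $2|d\phi|$.
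\sk
It follows that, for equivariant maps $u,v$,
$$\h{$E(u)\les E(v)\,$ if $u$ is harmonic and $E(u)<\infty$.}
\leqno(1.1.2)$$
Indeed, we may assume $E(v)<\infty$. Take $\delta=d(u,v)$, and let $w_j=(1-s_j)u+s_jv$ be the geodesic interpolation. Then $E(u)\les E(w_j)$. Convexity of the distance gives
$$|dw_j|\les(1-s_j)|du|+s_j|dv|+\delta|ds_j|,$$
and the right side tends to $|dv|$ in $L^2$.
\ms\nin
{\bf 1.2.~Harmonic bundles.}
A Hermitian metric $h$ on a flat bundle $(V,D)$ is the same as an equivariant map to $\GL_r(\C)/{\rm U}(r)$. Write $D=\nabla+\Psi$ with $\nabla$ unitary and $\Psi=\theta+\theta^*$ self-adjoint, where $\theta$ has type $(1,0)$. After normalizing the metric of the target, the energy is the integral of
$$\eta_h:=\sqrt{-1}\,\tr(\theta\wedge\theta^*).$$
If $h$ is harmonic (pluriharmonic in higher dimension), then $\nabla\theta=0$, so $\eta_h$ is closed. Moreover the connections
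$$D_t:=\nabla+t\theta+t^{-1}\theta^*\quad(|t|=1)$$
are flat, and $h$ is harmonic for them with the same energy, see \cite{Si2}. If $L$ is the local system of $D$, we denote that of $D_t$ by $t\cdot L$.
\sk
We will use the interior estimate of Eells and Sampson \cite{ES}. On a compact subset, the derivative of a harmonic map to $\GL_r(\C)/{\rm U}(r)$ is bounded in terms of its energy on a neighborhood. The bound is uniform for a convergent family of conformal structures. Applied to loops generating $\pi_1(U)$, it bounds the monodromy matrices in an orthonormal basis at the base point. Hence, for each $M$,
\sk\nin
(1.2.1)\quad the local systems on $U$ with a harmonic metric of energy at most $M$ form a relatively compact subset of the character variety.
\sk\nin
The next lemma adapts arguments of Corlette \cite{Co} and Simpson \cite{Si2}.
\ms\nin
{\bf Lemma~1.3.} {\it Let $L$ be a local system on $U$ with a harmonic metric of finite energy.
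\sk\nin
{\rm (i)} $L$ is semisimple, and the metric is unique up to a flat automorphism. So the class of $t\cdot L$ depends only on $L$.
\sk\nin
{\rm (ii)} The eigenvalues of the local monodromies have absolute value $1$.
\sk\nin
{\rm (iii)} $L$ is Hodge if and only if $t\cdot L\cong L$ for all $t$.}
\ms\nin
{\it Proof.} (i) Let $\pi$ be the orthogonal projection onto a flat subbundle, and let $\Psi'$ be the part of $\Psi$ which is off-diagonal for $\pi$. Flatness of the subbundle gives $\nabla\pi=-\Psi'$, and harmonicity means $\nabla(*\Psi)=0$. Therefore
$$d\,\tr(\pi*\!\Psi)=-|\Psi'|^2\,{\rm vol}.$$
The form $\tr(\pi*\!\Psi)$ is in $L^2$. Integrating against the $s_j$ of (1.1.1) with $\delta=0$, we get $\Psi'=0$. So the orthogonal complement is flat, and $L$ is semisimple.
\sk
Apply this to the graph of a flat isomorphism $g$ between two such harmonic bundles. It shows that the adjoint $g^*$ is flat. Then $g(g^*g)^{-1/2}$ is a flat isometry.
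\sk
(ii) Otherwise the local monodromy has positive translation length. A neighborhood of the puncture is a cylinder of infinite length, so the energy would be infinite.
\sk
(iii) A Hodge metric is harmonic, and has finite energy by the Ahlfors--Schwarz lemma \cite{GrSc}. Multiplying the Hodge bundles by powers of $t$ identifies $D_t$ with $D$. Conversely, take $t$ of infinite order. By (i) there is an isometry $g$ with $gD_tg^{-1}=D$. Then $\nabla g=0$ and $g\theta g^{-1}=t^{-1}\theta$. The eigenbundles $V_{\lambda}$ of $g$ are orthogonal and $\nabla$-parallel, and $\theta$ maps $V_{\lambda}$ to $V_{\lambda/t}\otimes\Omega^1$. Arranging the eigenvalues in chains $\lambda,\lambda/t,\dots$ gives a polarized complex variation. This proves the lemma.
\sk
By (ii) and Kronecker's theorem, integral variations are quasi-unipotent at the punctures.
\ms\nin
{\bf 1.4.~Energy in a family.}
Let $f:\Xb\to B$ be a smooth proper family of curves over a smooth connected curve, and let $X$ be the complement of a divisor which is \'etale over $B$. Let $\eta$ be a closed positive $(1,1)$-current on $X$ with locally bounded coefficients, and with locally finite mass near the divisor. Then
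$$\h{$\int_{X_b}\eta\,$ is equal to a constant for almost all $b\in B$.}
\leqno(1.4.1)$$
Indeed, the extension of $\eta$ by zero is closed by the Skoda--El Mir theorem \cite[Ch.~III, \S2]{Dem}. Its direct image under $f$ is a closed current of degree $0$.
\sk
Now let $L$ be an invariant local system on a degeneration, with total space $X$ over $B$. Since $\pi_1(B)$ is free, we have $\pi_1(X)=\pi_1(X_b)\rtimes\pi_1(B)$. Choosing an intertwiner for each free generator extends $L$ to $X$. The semisimplification of this extension still restricts to $L$, because $\pi_1(X_b)$ is normal. So
$$\h{$L$ extends to a semisimple local system on $X$.}
\leqno(1.4.2)$$
If $L$ has coefficients in $\QQ$, the same construction works over $\QQ$.
\sk
We use two results of Mochizuki. First, a semisimple local system on a smooth quasi-projective variety has a tame pluriharmonic metric $h$ for which the residues of $\theta$ have purely imaginary eigenvalues \cite[Thm.~25.28]{Mo2}. An eigenvalue $\alpha$ corresponds to monodromy eigenvalues of absolute value $\exp(\pm4\pi\,{\rm Im}\,\alpha)$, see \cite{Si1}. In our case the residues along the marked sections are therefore nilpotent. Second, a tame Higgs field with nilpotent residues is locally bounded for $h$ and the Poincar\'e metric \cite[Prop.~4.1]{Mo1}.
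\sk
Thus (1.4.1) applies to $\eta_h$. Let $e(L)$ denote the constant. By Fatou's lemma,
$$\h{$E(h|_{X_b})\les e(L)\,$ for all $b\in B$, with equality for almost all $b$.}
\leqno(1.4.3)$$
The connections $D_t$ are flat on the whole of $X$. So the $t\cdot L_b$ for $b\in B$ are the restrictions of a single local system $t\cdot L$ on $X$.
\bs\bs
\vbox{\centerline{\bf 2. Proof of Theorem 3}
\bs\nin
Here we bound $e(L)$ in terms of the $\psi_iL$ alone, and derive the three assertions.}
\ms\nin
{\bf 2.1.~The nearby fibers.}
Choose a local coordinate on $\Bb$ centered at $b_0$, and regard $b$ as a complex number. Near a node the family has an equation $zw=c\,b^a$ with $c>0$, $a\ges1$ and $|z|,|w|\les1$. Near a marked section choose a coordinate $z$, with $|z|\les1$, which vanishes on it. For small $b\ne0$, these coordinates divide $X_b$ into three kinds of parts:
\sk\nin
-- one {\it neck} for each node, conformal to $[0,\ell]\times\R/2\pi\Z$, where $\ell=-\log(c|b|^a)$;
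\sk\nin
-- one {\it cusp} for each marked point, conformal to $[0,\infty)\times\R/2\pi\Z$;
\sk\nin
-- one compact {\it core} for each $U_i$.
\sk\nin
The cores form a smooth family of surfaces with boundary over the whole disk. The central member $K_i$ is a deformation retract of $U_i$.
\sk
We let $b$ tend to $0$ along a ray. Given a subset of $B$ of measure zero, almost every ray meets it in a set of linear measure zero, so we can avoid it. Along the ray we trivialize the cores, keeping the angular coordinates on their boundaries. This can be done so that the conformal structures on $K_i$ stay in a compact family which does not depend on the ray.
\ms\nin
{\bf Proposition~2.2.} {\it Each $\psi_iL$ has a harmonic metric of finite energy, and
$$\psi_i(t\cdot L)\cong t\cdot\psi_iL\quad(|t|=1).$$}
\nin
{\it Proof.} Away from the nodes and the marked sections, lift the constant vector field in the direction of the ray. Its flow gives embeddings $j_b$ of larger and larger compact subsets of $U_i$ into $X_b$. The induced conformal structures converge smoothly on compact sets to that of $U_i$.
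\sk
The metrics $j_b^*h$ give equivariant harmonic maps $u_b$ of energy at most $e(L)$. Composing with elements of $\GL_r(\C)$, we make them agree at a base point. By the interior estimate and elliptic regularity, a subsequence converges smoothly on compact sets. After passing to a further subsequence the monodromy representations converge too, since each generator moves the image of the base point by a bounded distance.
\sk
The limit is a harmonic bundle on $U_i$ of energy at most $e(L)$. For each $t$, its connection $D_t$ is the limit of the $j_b^*D_t$. The character of $j_b^*D_t$ does not depend on $b$, and is that of $\psi_i(t\cdot L)$. The limit connections are semisimple by Lemma~1.3(i), so they are determined by their characters. This proves the proposition.
\sk
By Lemma~1.3(ii), the eigenvalues of the monodromy of $L$ around each neck have absolute value $1$.
\sk
Let $\Sigma$ denote the set of classes of invariant local systems $L'$ with $\psi_iL'\cong\psi_iL$ for all $i$. The eigenvalues around the necks and cusps are the same for all $L'\in\Sigma$.
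\ms\nin
{\bf Proposition~2.3.} {\it There is a constant $M$ such that $e(L')\les M$ for all $L'\in\Sigma$.}
\ms\nin
{\it Proof.} We construct a metric of small energy on $L'_b$. The letter $C$ will denote constants which depend neither on $L'$ nor on $b$. Put $N=\GL_r(\C)/{\rm U}(r)$.
\sk
{\it Cores.} Fix a metric on the flat bundle $(V_i,D_i)$ of $\psi_iL$ over $K_i$. Split a Jordan--H\"older filtration of $L'|_{K_i}$ smoothly. This identifies its flat bundle with $(V_i,D_i+\nu)$, where $\nu$ is strictly block triangular for a decomposition of $(V_i,D_i)$ into simple summands. Rescaling the summands is an automorphism of $(V_i,D_i)$, and makes $\nu$ as small as we like. So $L'|_{K_i}$ has a metric whose equivariant map has derivative at most $C$. We use this metric for every small $b$ on the ray. Its energy is at most $C$.
\sk
{\it Half-cylinders.} On a boundary circle of $K_i$, the metric is a path $\gamma:\R\to N$ of speed at most $C$ with $\gamma(\varphi+2\pi)=A\gamma(\varphi)$. Here $A$ is the monodromy. Put $P=\gamma(0)$, and choose a $P$-orthonormal basis in which $A$ is upper triangular. The diagonal entries have absolute value $1$. The other entries are at most $C$, because $d(P,AP)\les C$. For $y\ges1$ set
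$$g_y={\rm diag}(y^{-1},\dots,y^{-r}),\qquad P_y=g_yP.$$
The $(\alpha,\beta)$-entry of $g_y^{-1}Ag_y$ is $y^{\alpha-\beta}A_{\alpha\beta}$, and the diagonal part of $A$ fixes $P$. Hence
$$d(P_y,AP_y)\les C/y,\qquad|\partial_yP_y|\les C/y.$$
For $0\les\varphi\les2\pi$, let $v(y,\varphi)$ run at constant speed along the geodesic from $P_y$ to $AP_y$. Extend $v$ equivariantly in $\varphi$. By convexity of the distance,
$$|dv|\les C/y,\qquad d\bigl(v(y,\varphi),\gamma(\varphi)\bigr)\les C(1+\log y)\qquad(y\ges1).
\leqno(2.3.1)$$
For $0\les y\les1$, let $v$ be the geodesic homotopy from $\gamma$ to $v(1,\cdot)$. We have extended $\gamma$ to the half-cylinder $y\ges0$ with energy at most $C$. This defines the metric on the cusps.
\sk
{\it Necks.} On a neck of length $\ell$, use this construction from each end up to $y=\ell/3$. Let $\gamma,\gamma'$ be the two boundary paths, compared by parallel transport along the lines on which $\varphi$ is constant. The number
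$$\delta:=\max_{\varphi}\,d\bigl(\gamma(\varphi),\gamma'(\varphi)\bigr)$$
depends on $L'$. It does not depend on $b$, since $b$ stays on a ray and the flat bundle is defined on the total space. Fill in the middle third by the geodesic homotopy. By (2.3.1) and convexity, its derivative is at most $C/\ell$ in the direction of $\varphi$, and at most $C(\delta+\log\ell)/\ell$ in the direction of $y$. So the middle third has energy at most
$$C\bigl(1+(\delta+\log\ell)^2\bigr)/\ell.$$
For fixed $L'$, this tends to $0$ as $b\to0$.
\sk
Thus $L'_b$ has a Lipschitz metric of energy at most $C+o(1)$. Choose $b\to0$ so that equality holds in (1.4.3) for $L'$. Then (1.1.2) gives $e(L')\les C$. This proves the proposition.
\ms\nin
{\bf 2.4.~Proof of Theorem~3(i).}
Invariance under $\pi_1(B)$ and the conditions $\psi_iL'\cong\psi_iL$ are equations between traces. The latter conditions imply quasi-unipotence at the marked points. So $\Sigma$ is Zariski-closed in the character variety of a fixed fiber $X_b$. It is compact by Proposition~2.3, (1.4.3) and (1.2.1). A compact affine variety is finite.
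\ms\nin
{\bf 2.5.~Proof of Theorem~3(ii).}
We apply Lemma~1.3(iii) throughout. If $L_b$ is Hodge, then $t\cdot L$ and $L$ are isomorphic on $X_b$, hence on every fiber. Proposition~2.2 gives $t\cdot\psi_iL\cong\psi_iL$, so $\psi_iL$ is Hodge.
\sk
Conversely, suppose all the $\psi_iL$ are Hodge. Proposition~2.2 shows that $t\cdot L_b\in\Sigma$ for all $t$. The character of $t\cdot L_b$ is continuous in $t$, and $\Sigma$ is finite. Hence $t\cdot L_b\cong L_b$ for all $t$, and $L_b$ is Hodge.
\ms\nin
{\bf 2.6.~Proof of Theorem~3(iii).}
One implication is clear. Suppose the $\psi_iL$ are integral. The finite set $\Sigma$ is then defined by equations over $\QQ$. So $L$ and its extension (1.4.2) can be taken with coefficients in a number field. Let $K$ be its completion at a finite place, and let $\rho:\pi_1(X)\to\GL_r(K)$ be the monodromy. It suffices to prove, for every such $K$, that $\rho(\pi_1(X_b))$ is bounded. We know that
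$$\h{the image of the fundamental group of each core is bounded.}
\leqno(2.6.1)$$
Indeed, a semisimple representation with bounded traces is bounded, and a representation of a finitely generated group is bounded if its semisimplification is.
\sk
Let $G$ be the identity component of the Zariski closure of the image of $\rho$. It is reductive, and we enlarge $K$ so that it splits. Let $X'\to X$ be the finite \'etale cover corresponding to $\rho^{-1}(G(K))$. Normalization gives a smooth proper family $\Xb{}'\to B$, possibly with disconnected fibers, in which the complement of $X'$ is \'etale over $B$. The morphism $G\to G^{\rm ad}\times G/G^{\rm der}$ is finite. So it is enough to show that the fundamental group of a component of $X'_b$ fixes a point of $N$ in each of two cases:
\sk\nin
(1) $N$ is the Bruhat--Tits building of $G^{\rm ad}$;
\sk\nin
(2) $N=\R$, with the action by translations through the valuation of a character of $G$.
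\sk
In case (1) we use \cite[Thm.~A]{BDDM}. For a Zariski-dense representation of the fundamental group of a smooth quasi-projective variety in a semisimple group over $K$, it provides a locally Lipschitz equivariant pluriharmonic map $u$ to the building. The restriction of $u$ to any smooth algebraic curve is harmonic. Moreover $u$ has finite energy near each smooth boundary point with quasi-unipotent local monodromy. Here this includes every point of $\Xb{}'\setminus X'$.
\sk
In case (2) the action is given by a class in $H^1(X',\R)$. It extends to $\Xb{}'$ by (2.6.1). By \cite{De2} it is the real part of the class of a closed holomorphic $1$-form $\omega$ on $\Xb{}'$. Then $u=\int{\rm Re}\,\omega$ has the same properties.
\sk
Outside a closed set of Hausdorff codimension at least $2$, the map $u$ is given locally by pluriharmonic functions $u_{\alpha}$ in Euclidean coordinates on an apartment. The form
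$$\eta=\sqrt{-1}\,\textstyle\sum_{\alpha}\partial u_{\alpha}\wedge\overline{\partial}u_{\alpha}$$
is well defined, closed and positive there, and is locally bounded on $X'$. By \cite[Thm.~6.4]{GS} there are locally cutoff functions $\chi_j\to1$, vanishing near the singular set, with $\int|du|^2|d\chi_j|\to0$. So $\eta$ is a closed current on $X'$. By (1.4.1), the energy of $u|_{X'_b}$ equals a constant $e$ for almost all $b$.
\sk
Pull back the decomposition of 2.1 to $X'_b$. On each core, and on the adjacent cusps, take the constant map to a fixed point of its fundamental group. Such a point exists by (2.6.1). The monodromy around a neck fixes the points attached to its two ends, hence also the geodesic between them. Map the neck onto this geodesic at constant speed. The length of the geodesic does not change along a ray, so the total energy is $O(1/|\log|b||)$. By (1.1.2) we get $e=0$. Thus $u$ is constant along almost every fiber, and its value is the required fixed point. This completes the proof of Theorem~3.
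\ms\nin
{\bf Remark~2.7.} It is essential that $B$ be algebraic. Over a punctured disk, every representation of the fundamental group of the dual graph is invariant and has trivial $\psi_i$. The linear model of Theorem~3(i) is the fact that the global invariants in $H^1$ of a family of projective curves are pure of weight $1$, so that they meet $W_0$ of the limit mixed Hodge structure trivially.
\bs\bs
\vbox{\centerline{\bf 3. Fields of definition and conjugates}
\bs\nin
We now combine Theorem~3 with spreading out to obtain Theorems~1 and 2 and the corollaries.}
\ms\nin
{\bf 3.1.~Descent.}
Let $L$ be a semisimple local system on a hyperbolic curve $U$.
\sk\nin
(3.1.1)\quad If $L$ descends to $k$, then its orbit under $\pi_1(T,x)$ is finite for {\it every} family defined over $k$, with smooth connected base $T$, which has fiber $U$ at a $k$-generic point $x$.
\sk\nin
Let $(T_1,x_1)$ be as in the definition of descent. The identification of the two fibers with $U$ is a point of the scheme of isomorphisms between the two families over $T\times T_1$. Let $T_2$ be the smooth part of the closure of this point in the $k$-Zariski topology. The orbit under $\pi_1(T_2)$ is finite, because $T_2$ maps to $T_1$. The map $T_2\to T$ is dominant, so the image of $\pi_1(T_2)$ has finite index in $\pi_1(T)$.
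\sk\nin
(3.1.2)\quad $L$ descends to $k$ if $U$ is defined over $k$, or if $L$ is of geometric origin. In the second case $L$ is also absolute.
\sk\nin
In the first case take $T$ to be a point. In the second, spread out $U$, its open subset and the morphism $q$ over $k$. The class of $R^jq_*\C$ is then fixed by $\pi_1(T)$, and it has only finitely many direct factors up to isomorphism. Moreover $L^{\sigma}$ is a direct factor of $R^jq^{\sigma}_*\C$ on the open subset, since the Gauss--Manin connection is algebraic. So it is of geometric origin, and hence is an integral variation.
\sk\nin
(3.1.3)\quad If $U$ is defined over $k$ and $L$ is absolute, then the flat bundle of $L$ is defined over $k$.
\sk\nin
Spread out a logarithmic extension of the flat bundle. We get a family of logarithmic connections on the fixed compactification of $U$, parametrized by a smooth connected $T$ and defined over $k$. The given connection lies over a $k$-generic point. All $k$-generic points are conjugate under $\Aut(\C/k)$. So the traces of monodromy are holomorphic functions on $T$ which take algebraic values outside a countable union of proper subvarieties. By Baire's theorem they are constant. The flat bundle of $L$ is therefore the semisimplification of the fiber at a $k$-point. Semisimplification commutes with the extension $k\subset\C$, because $k$ is algebraically closed.
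\ms\nin
{\bf Proposition~3.2.} {\it Let $L$ be an invariant local system on a degeneration, and $b\in B$.
\sk\nin
{\rm (i)} If all the $\psi_iL$ descend to $k$, then so does $L_b$.
\sk\nin
{\rm (ii)} $L_b$ is absolute if and only if all the $\psi_iL$ are absolute.}
\ms\nin
{\it Proof.} (i) Spread out the degeneration over $k$. We obtain a smooth connected $T$ with a $k$-generic point $x$, and a smooth family of curves $\overline{\Bc}\to T$ with a section $\beta$, whose fiber at $x$ is $(\Bb,b_0)$. We also obtain a stable pointed family over $\overline{\Bc}$ which is smooth over $\Bc:=\overline{\Bc}\setminus\beta(T)$. Shrink $T$ and pass to a finite \'etale cover. Then $\Bc\to T$ is a topological fiber bundle with fiber $B$, and the $U_i$ extend to families of hyperbolic curves $\Uc_i\to T$ inside the stable curve over $\beta(T)$.
\sk
We claim that $L_b$ has a finite orbit under $\pi_1(\Bc,b)$. This does not depend on $b$, so take $b$ near $b_0$. There is an exact sequence
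$$\pi_1(B,b)\to\pi_1(\Bc,b)\to\pi_1(T,x)\to1.
\leqno(3.2.1)$$
By (3.1.1), a subgroup $\Gamma\subset\pi_1(T,x)$ of finite index fixes all the $\psi_iL$. Lift an element of $\Gamma$ to a loop $\gamma$ in a small punctured tubular neighborhood of $\beta(T)$. The stable family is a submersion along the $\Uc_i$. So the monodromy of $\gamma$ preserves each core up to isotopy, and acts on its fundamental group by the monodromy of $\Uc_i\to T$. Hence
$$\psi_i(\gamma L)\cong\psi_iL\quad\h{for all}\,\,i.$$
The class $\gamma L$ is fixed by $\pi_1(B,b)$, whose image in (3.2.1) is normal. Thus $\gamma L\in\Sigma$. Any other lift of the same element differs from $\gamma$ by an element of $\pi_1(B,b)$. So the orbit of $L$ under the inverse image of $\Gamma$ lies in $\Sigma$, which is finite by Theorem~3(i). The claim follows, and gives (i).
\sk
(ii) Extend $L$ to $X$ by (1.4.2). Resolve the singularities of the total space at the nodes. The fiber over $b_0$ and the marked sections then form a reduced divisor with normal crossings. Take a locally free logarithmic extension of the flat bundle \cite{De1}. The induced relative connection restricts to a regular singular connection on $U_i$. Its monodromy along a loop is the limit of the monodromies along nearby loops in $X_b$. Its semisimplification is therefore $\psi_iL$.
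\sk
This construction is algebraic, so it commutes with conjugation. Conjugation also preserves semisimplicity and rational eigenvalues of residues. Hence $L^{\sigma}$ is an invariant local system on the conjugate degeneration, and
$$\psi_i(L^{\sigma})\cong(\psi_iL)^{\sigma}.
\leqno(3.2.2)$$
The operation $\psi_i$ also commutes with change of coefficients by $\tau\in\Aut(\C)$. Now apply Theorem~3(iii) to $L^{\sigma}$, and Theorem~3(ii) to each ${}^{\tau}(L^{\sigma})$. This proves the proposition.
\ms\nin
{\bf 3.3.~Proof of Theorem~1.}
The normalization $Y^{\nu}$ of $Y$ is a finite covering space of the normalization of $Z$, and so is an irreducible algebraic variety. By (3.1.2) and Proposition~3.2(i), the local system at some point of $Y^{\nu}$ descends to $k$. Any two points of $Y^{\nu}$ lie in the image of a smooth connected affine curve. Applying Proposition~3.2(i) again, with a smooth fiber over $b_0$, we get
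$$\h{$L$ descends to $k$ for every $(z,L)\in Y$.}
\leqno(3.3.1)$$
\sk
Since $k$ is countable, we can choose $(z,L)\in Y$ such that every closed subvariety of $S$ which is defined over $k$ and contains $z$ also contains $Z$. Let $W\supset Z$ be the closure of $z$ in the $k$-Zariski topology. Then $z$ is a $k$-generic point of $W$, and in particular a smooth point. Take a resolution $\widetilde{W}\to W$ over $k$ which is an isomorphism near $z$.
\sk
By (3.3.1) and (3.1.1), the connected component $W'$ of $\M\times_S\widetilde{W}$ through $(z,L)$ is a finite covering of $\widetilde{W}$. Join $(z,L)$ to any other point of $W'$ by a curve, and apply Theorem~3(ii) to every ${}^{\tau}\!L$. This shows that $W'$ maps into $\NL$.
\sk
The map $W'\to\M$ is proper. Its image $Y'$ is thus an irreducible closed analytic subset which lies in $\NL$ and is finite over $W$. Near $(z,L)$ it coincides with $p^{-1}(W)$. So it contains an open subset of $Y$, and hence all of $Y$. Maximality gives $Y=Y'$. Therefore $Z=W$, which is defined over $k$.
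\ms\nin
{\bf 3.4.~Proof of Theorem~2.}
By (3.1.2) and Proposition~3.2(ii), some point of $Y^{\nu}$ is absolute. As in 3.3, the same proposition with a smooth fiber over $b_0$ carries this to every point. The last assertion is (3.1.3).
\ms\nin
{\bf 3.5.~Proof of Corollary~1.}
Let $c$ be the given $k$-point. There are a smooth pointed curve $(\Bb,b_0)$ and a morphism $B\to Y^{\nu}$ such that the induced map to $\overline{M}_{g,n}$ sends $b_0$ to $c$. After a finite base change and shrinking, stable reduction gives a degeneration whose fiber over $b_0$ represents $c$. This fiber is defined over $k$, and so are the $U_i$. Theorem~1 applies. A totally degenerate curve is a union of three-pointed rational curves, and is defined over $\QQ$.
\ms\nin
{\bf 3.6.~Proof of Corollary~2.}
Statement (c) is a case of (a). Statement (b) gives (3.3.1), so it implies (a) by 3.3. It remains to deduce (b) from (c).
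\sk
First let $L$ be an integral variation on a sphere with $n$ punctures. We use induction on $n$, the case $n=3$ being clear. If the corresponding point of $\NL$ is special, then the curve is defined over $\QQ$ by (c), and $L$ descends by (3.1.2).
\sk
Otherwise the point lies on an algebraic curve in $\NL$ with non-constant image in $M_{0,n}$. Since $M_{0,n}$ is affine, this curve gives a degeneration with a singular fiber over $b_0$. Each $U_i$ is then a sphere with fewer than $n$ punctures. The $\psi_iL$ are integral variations by Theorem~3(ii),(iii), so they descend by induction. Hence $L$ descends by Proposition~3.2(i).
\sk
Now let $L$ be an integral variation on an arbitrary hyperbolic curve $U$. Choose a dense open subset $U'\subset U$ and a finite \'etale map $q$ from $U'$ to a sphere with at least three punctures. Then $q_*(L|_{U'})$ is an integral variation, and so it descends. Spread out $U$, $U'$ and $q$ over a base $T$ defined over $\QQ$. By (3.1.1), the class of $q^*q_*(L|_{U'})$ has a finite orbit under $\pi_1(T)$. So does its direct factor $L|_{U'}$. Since $\pi_1(U')\to\pi_1(U)$ is surjective, $L$ descends.
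\ms\nin
{\bf Remarks~3.7.} (i) Descent and absoluteness are properties of a single point of $\NL$, and we proved them at every point of $Y$. So the conclusions of Theorems~1 and 2 also hold for every special subvariety which is joined to $Y$ by a finite chain of special subvarieties.
\sk
(ii) The induction in 3.6 does not change the rank. In genus $0$, statement (c) in rank $r$ therefore implies (A) in rank $r$ for families over $\QQ$.
\sk
(iii) All the limits of a zero-dimensional special subvariety are equal to the point itself. This is why our method gives no information on (c).

\end{document}
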